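\documentclass[12pt]{amsart}
\usepackage{amsthm, amsmath, amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\uhp}{\mathbb{H}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\ap}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ord}{Ord}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{The corona theorem for bounded rational functions on the polydisk}
\author{Claude}
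\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the corona problem on the polydisk for rational data, in every
dimension and with arbitrary boundary singularities. The norm of the
solution is bounded by a polynomial in the degree of the data and the
reciprocal of their lower bound. On the bidisk we show that the solution
can also be chosen rational, and that finitely generated projective modules
over the ring of bounded rational functions are free. As an application, we
characterize the two-variable rational systems that rational feedback can
stabilize when singularities on the torus are allowed. The proofs adapt the
method of local models for stable polynomials that Knese used to study
boundary integrability.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $f=(f_1,\dots,f_m)$ be analytic on the polydisk $\D^d$, and suppose that
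its Euclidean norm satisfies
\begin{equation}\label{corona}
0<\delta\le |f(z)|\le 1 \qquad (z\in\D^d).
\end{equation}
The corona problem asks for bounded analytic functions $g_1,\dots,g_m$ with
\begin{equation}\label{bezout}
f_1g_1+\dots+f_mg_m=1.
\end{equation}
Carleson \cite{Carleson} proved that they exist when $d=1$. Here we prove
that they exist for every $d$ when the $f_j$ are rational.

On the disk the rational case is an exercise in the Euclidean algorithm. In
several variables a bounded rational function $Q/P$ need not extend
continuously to the boundary. Its denominator is \emph{stable}, meaning that
it has no zeros in $\D^d$, but it may vanish on the torus $\T^d$. As $d$
grows, the singularities can fill curves and surfaces \cite{Krajina}.

The positive results that we know for $d\ge2$ do not give bounded solutions
for such data.
\begin{itemize}
\item Gelfand theory handles data that are continuous on $\overline{\D}^d$.
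For rational functions without poles on $\overline{\D}^d$ there is the
polydisk Nullstellensatz \cite{BMRS}.
\item Brudnyi \cite{Brudnyi} handles the slice algebra, where the
one-variable slices of the data form relatively compact subsets of
$H^\infty(\D)$. The function $\phi$ in Example \ref{first} lies outside this
algebra.
\item For arbitrary data, Li \cite{Li} and Lin \cite{Lin} obtain solutions in
$H^p(\D^d)$ for finite $p$. See also \cite{TW}.
\item The Toeplitz corona theorems of \cite{AM,BT} give bounded solutions,
but they assume an operator inequality in place of \eqref{corona}.
\end{itemize}

Our method comes from Knese's paper \cite{Knese24} on the integrability of
$Q/P$ in two variables. There $P$ is replaced near a boundary zero by a
product of elementary factors, the local model of \cite{BKPS}. The remaining
analysis is done in one variable, with the other variable treated as a real
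parameter. We show that the local model also determines the maximal ideals
lying over a singularity. In higher dimensions no such factorization is
available, and even the bounded quotients $Q/P$ are hard to describe
\cite{BKPS2}. We therefore combine the real parameter method with a much
coarser model, which turns out to suffice for \eqref{bezout}.

\subsection{First Example}

The following example shows what a singularity contributes to the problem.

\begin{example}\label{first}
Let
\[
b=\frac{(1-z)(1-w)}{2-z-w},\qquad \phi=2b-1=\frac{2zw-z-w}{2-z-w}.
\]
The function $\phi$ is inner, and its only singularity in $\overline{\D}^2$
is $(1,1)$. Pass to the upper half-plane $\uhp$ by writing
$z=\frac{1+ix}{1-ix}$ and $w=\frac{1+iy}{1-iy}$. Then
\[
b=\frac{-2ixy}{x+y-2ixy}.
\]
Fix $s\in\uhp$ and let $x\searrow0$ along the curve $y=-x+sx^2$. We find that
$b\to 2i/(s+2i)$. The point $(1,1)$ thus carries a whole disk of limiting
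values, and \eqref{corona} imposes a condition at each of them.

For instance, $\phi$ and $1-z$ have no common zero in
$\overline{\D}^2\setminus\{(1,1)\}$, and $\phi$ has non-tangential limit $-1$
at $(1,1)$. Yet this pair fails \eqref{corona}, as one sees by taking $s=2i$.
The pair $f_1=\phi$, $f_2=1-z+b^2$ has no such defect, and indeed
\[
f_2-\tfrac14(\phi+2)f_1=\tfrac54-z .
\]
Dividing by the right side solves \eqref{bezout}, even though both numerators
vanish at $(1,1)$. $\diamond$
\end{example}

\subsection{Main Theorems}

Any finite family of bounded rational functions on $\D^d$ can be written over
a common stable denominator. Our first theorem therefore covers all rational
data.

\begin{theorem}\label{mainthm}
For each $d$ there is a constant $C$ with the following property. Let
$P,Q_1,\dots,Q_m$ be polynomials of degree at most $N$ in each of $d$
variables, where $N\ge1$ and $P$ has no zeros in $\D^d$. Suppose that
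$f=(Q_1/P,\dots,Q_m/P)$ satisfies \eqref{corona}. Then \eqref{bezout} has an
analytic solution $g=(g_1,\dots,g_m)$ with
\[
\sup_{\D^d}|g|\le C\,(N/\delta)^{C}.
\]
\end{theorem}

The bound depends neither on $m$ nor on the position of the zeros of $P$.

In two variables we can stay within the rational functions. Let $\mcR$ be the
ring of rational functions that are analytic and bounded on $\D^2$.

\begin{theorem}\label{ratthm}
Functions $f_1,\dots,f_m\in\mcR$ generate the unit ideal of $\mcR$ if and
only if $\inf_{\D^2}|f|>0$.
\end{theorem}

The same analysis determines the projective modules over $\mcR$.

\begin{theorem}\label{freethm}
Every idempotent matrix $E$ over $\mcR$ factors as $E=UV$, where $U$ and $V$
are matrices over $\mcR$ with $VU=I$. Equivalently, every finitely generated
projective $\mcR$-module is free.
\end{theorem}

Together these two theorems characterize feedback stabilizability for
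two-variable systems with boundary singularities. See Corollary
\ref{feedback}.

\begin{remark}
We make no claim about arbitrary bounded data. By polynomial approximation
and normal families, a bound in Theorem \ref{mainthm} that is independent of
$N$ would imply the corona theorem for all of $H^\infty(\D^d)$. We also leave
open whether the solutions can be chosen rational when $d\ge3$. For $d=2$,
our proof of Theorem \ref{ratthm} does not bound the norm or the degree of
the rational solution. $\diamond$
\end{remark}

\section{Outline of the proofs}

Sections \ref{sec:local} and \ref{sec:bidisk} treat the bidisk. Each factor
of the local model gives a bounded function that behaves like $b$ in Example
\ref{first}. Near the singularity, every bounded $Q/P$ is asymptotic to a
polynomial in these functions. The orders of contact between the factors
force their joint cluster set to be a tree of disks, which is polynomially
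convex and contractible. The first property gives Theorem \ref{ratthm} and
the second gives Theorem \ref{freethm}.

Sections \ref{sec:onevar}--\ref{sec:polydisk} prove Theorem \ref{mainthm} and
can be read independently. We work on $\uhp^d$, start from the smooth
solution $\bar f/|f|^2$, and make it analytic one variable at a time. Each
step integrates derivatives of $f$ over all scales above a boundary point. We
must therefore show that $\partial_kf$ is appreciable at only a bounded
number of scales of the $k$-th variable. Moreover, these scales must not move
when the other variables are rescaled.

A one-variable inequality, averaged over the real parameters, bounds
$\partial_kf$ by a quantity that involves only the denominator. It measures
how much $|P|$ drops when we change the sign of the $k$-th variable, together
with any others we choose. We then model $P$ at each scale by its dominant
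monomials. Stability forces this model to be even or odd under one of the
allowed sign changes, unless the $k$-th variable is near one of finitely many
scales.

\section{Local theory: the cluster set at a boundary zero}\label{sec:local}

Write $\bar P(x,y)=\overline{P(\bar x,\bar y)}$, and let $\C\{x,y\}$ be the
ring of convergent power series. We use the following known result. Part (a)
is from \cite{BKPS}; see also \cite[Section 3]{Knese24}. Part (b) was
conjectured and partly proved in \cite{BKPS}, completed by Koll\'ar
\cite{Kollar}, and reproved in \cite{Knese24}.

\begin{theorem}\label{model}
Let $P\in\C[x,y]$ vanish at the origin, have no zeros in $\uhp^2$, and share
no factor with $\bar P$.
\begin{enumerate}
\item[(a)] Near the origin,
\[
P=u\prod_{j=1}^{M}\bigl(y+q_j(x)+x^{2L_j}\psi_j(x^{1/n})\bigr).
\]
Here $u\in\C\{x,y\}$ is a unit and $n,L_j$ are positive integers. Each
$\psi_j$ is analytic at $0$ with $\Im\psi_j(0)>0$. Each $q_j\in\R[x]$
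satisfies $q_j(0)=0$, $q_j'(0)>0$ and $\deg q_j<2L_j$.
\item[(b)] For $Q\in\C\{x,y\}$, the quotient $Q/P$ is bounded on a punctured
neighborhood of the origin in $\R^2$ if and only if $Q$ belongs to the
product ideal
\[
\mathcal I=\prod_{j=1}^M\,(y+q_j(x),\,x^{2L_j}).
\]
\end{enumerate}
\end{theorem}

Fix such a $P$, set $c_j=\psi_j(0)$, and define
\[
\widehat P=\prod_{j=1}^M(y+q_j(x)+c_jx^{2L_j}),\qquad
s_j=\frac{y+q_j(x)}{x^{2L_j}},\qquad \beta_j=\frac1{s_j+c_j}.
\]
The model in \cite{Knese24} has $i$ in place of $c_j$. We keep these
constants because we need limits as well as bounds.

Let $\Lambda\subset\C^M$ be the set of cluster values of
$\beta=(\beta_1,\dots,\beta_M)$ as $(x,y)\to(0,0)$ in $\uhp^2$. This section
proves the following.

\begin{prop}\label{cluster}
As $(x,y)\to(0,0)$ in $\uhp^2$, the following hold.
\begin{enumerate}
\item[(i)] The map $\beta$ stays bounded, and $P/\widehat P\to u(0,0)$.
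\item[(ii)] For each $Q\in\mathcal I$ there is a polynomial $\pi_Q$ with
$Q/P-\pi_Q(\beta)\to0$.
\end{enumerate}
Moreover, the compact set $\Lambda$ is polynomially convex and contractible.
\end{prop}

\begin{proof}
Suppose that $s_j$ has a finite limit along a sequence in $\uhp^2$ tending to
the origin. Since $q_j$ has real coefficients,
$\Im q_j(x)=(q_j'(0)+O(|x|))\Im x$. Hence, eventually,
\[
\Im (x^{2L_j}s_j)=\Im y+\Im q_j(x)\ge \tfrac12q_j'(0)\Im x>0 .
\]
It follows that $\Im x=O(|x|^{2})$, so $x^{2L_j}/|x|^{2L_j}\to1$. The same
inequality now shows that the limit of $s_j$ lies in $\overline{\uhp}$. As
$\Im c_j>0$, the function $\beta_j$ is bounded near the origin, and its
cluster values lie in the closed disk
\[
D_j=\{1/(s+c_j): s\in\overline{\uhp}\}\cup\{0\}.
\]
The ratio of the $j$-th factors of $P$ and $\widehat P$ is
$1+(\psi_j-c_j)\beta_j$, which tends to $1$. This proves (i).

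Dividing $y+q_j$ and $x^{2L_j}$ by the $j$-th factor of $\widehat P$ gives
$1-c_j\beta_j$ and $\beta_j$. So each of the standard generators of
$\mathcal I$, divided by $\widehat P$, is a polynomial in $\beta$. This
proves (ii).

Next we find equations for $\Lambda$. For $j\ne k$ consider the order of
contact
\[
O_{jk}=\min\{\Ord(q_j-q_k),\,2L_j,\,2L_k\},
\]
where $\Ord$ is the order of vanishing at $0$. Let $\gamma_{jk}\in\R$ be the
coefficient of $x^{O_{jk}}$ in $q_j-q_k$. Put $\iota_{jk}=1$ if
$2L_j=O_{jk}$, and $\iota_{jk}=0$ otherwise. Multiply the identity
\[
x^{2L_j}s_j-x^{2L_k}s_k=q_j-q_k
\]
by $x^{-O_{jk}}\beta_j\beta_k$ and pass to the limit. Every
$\lambda\in\Lambda$ then satisfies
\begin{equation}\label{relations}
\iota_{jk}(1-c_j\lambda_j)\lambda_k-\iota_{kj}(1-c_k\lambda_k)\lambda_j
=\gamma_{jk}\lambda_j\lambda_k .
\end{equation}
Let $\Lambda'$ be the set of points of $D_1\times\dots\times D_M$ that
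satisfy all of these equations. It is polynomially convex and contains
$\Lambda$. We claim that $\Lambda'=\Lambda$.

Along $x=y=it$ we have $\beta\to0$, so $0\in\Lambda$. Let
$\lambda\in\Lambda'$ be nonzero. Among the indices $k$ with $\lambda_k\ne0$,
choose one with $L_k$ maximal, and write $\lambda_k=1/(s+c_k)$ with
$s\in\overline{\uhp}$. For $j\ne k$, dividing \eqref{relations} by
$\lambda_k$ gives
\begin{equation}\label{linear}
(\iota_{jk}c_j+\iota_{kj}s+\gamma_{jk})\lambda_j=\iota_{jk}.
\end{equation}
When $L_j\le L_k$, the coefficient of $\lambda_j$ is nonzero. Indeed, if
$\iota_{jk}=1$ it has positive imaginary part. If $\iota_{jk}=0$, then
$\iota_{kj}=0$ and $\gamma_{jk}\ne0$. So $s$ determines $\lambda_j$ whenever
$L_j\le L_k$.

Now let $x\searrow0$ along the curve
\[
y=-q_k(x)+(s+i\sqrt x)\,x^{2L_k}.
\]
The curve lies in $\R\times\uhp$, and $\beta$ is continuous at its points.
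Hence a cluster value $\lambda^*$ of $\beta$ along it belongs to $\Lambda$.
We have $\lambda^*_k=\lambda_k$, so \eqref{linear} gives
$\lambda_j^*=\lambda_j$ when $L_j\le L_k$. When $L_j>L_k$, the bound
$|y+q_j(x)|\ge x^{2L_k+1/2}$ gives $\lambda_j^*=0=\lambda_j$. Thus
$\lambda=\lambda^*\in\Lambda$, and the claim follows.

It remains to prove contractibility. For every $k$ and every
$s\in\overline{\uhp}$, the curve above produces a point
$\lambda^{(k)}(s)\in\Lambda$, and all nonzero points of $\Lambda$ arise in
this way. By \eqref{linear}, its $j$-th coordinate is
\begin{itemize}
\item $1/(s+c_j)$ if $(L_j,q_j)=(L_k,q_k)$,
\item $0$ for all other $j$ with $L_j\ge L_k$,
\item independent of $s$ if $L_j<L_k$.
\end{itemize}
Distinct pairs $(L_k,q_k)$ therefore give disjoint copies of
$\overline{\uhp}$. The closure of each copy is a closed disk, obtained by
adding the single point $\lambda^{(k)}(\infty)$. That point is either $0$ or
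belongs to a copy with a smaller value of $L$. Taking the copies in order of
increasing $L$, we build $\Lambda$ from $\{0\}$ by repeatedly attaching a
closed disk at one point. Hence $\Lambda$ is contractible.
\end{proof}

\section{Rational solutions on the bidisk}\label{sec:bidisk}

Suppose $Q/P\in\mcR$ is in lowest terms. Then $|Q|\le C|P|$ on
$\overline{\D}^2$, so B\'ezout's theorem leaves $P$ only finitely many zeros
there. They all lie on $\T^2$. Indeed, by Hurwitz's theorem a zero on
$\T\times\D$ or $\D\times\T$ would produce a whole disk of zeros. Taking
products, we see that finitely many elements of $\mcR$ have a common
denominator $P$ whose zero set in $\overline{\D}^2$ is a finite set
$Z\subset\T^2$.

Fix such a $P$. Let $\mcA$ be the closed subalgebra of $H^\infty(\D^2)$
generated by the bounded functions $Q/P$ with $Q\in\C[z,w]$. It contains the
polynomials, and $\mcA\cap\mcR$ is dense in it. Let $X$ be its space of
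characters, and define $\rho:X\to\overline{\D}^2$ by
$\rho(\chi)=(\chi(z),\chi(w))$.

\begin{prop}\label{spectrum}
Every character of $\mcA$ is a limit of evaluations at points of $\D^2$. The
fiber $\rho^{-1}(\zeta)$ is a single point for
$\zeta\in\overline{\D}^2\setminus Z$, and it is contractible for
$\zeta\in Z$.
\end{prop}

\begin{proof}
Suppose that $\rho(\chi)=\zeta\notin Z$. Then
$P(\zeta)\chi(Q/P)=Q(\zeta)$. All elements of $\mcA$ extend continuously to
$\zeta$, and $\chi$ is evaluation there.

Now let $\zeta\in Z$. After a rotation we may take $\zeta=(1,1)$ and use the
coordinates of Example \ref{first}. Clearing denominators multiplies $P$ by a
local unit. It yields a polynomial with no zeros in $\uhp^2$ and finitely
many zeros in $\R^2$.

This polynomial shares no factor with its reflection. Such a factor would
have no zeros in $\uhp^2$ or $(-\uhp)^2$. By Hurwitz's theorem, its nonzero
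slices with one variable fixed and real would have only real roots. This
would give infinitely many zeros in $\R^2$. Section \ref{sec:local} therefore
applies, and we absorb the extra unit into $u$.

We first show that $\mcA$ contains substitutes for the $\beta_j$. Choose
$\eta\in\C[z,w]$ that is divisible by $(1+z)(1+w)$, vanishes on
$Z\setminus\{\zeta\}$, and has $\eta(\zeta)=1$. Since $\beta_j\widehat P$ is
a polynomial in $(x,y)$, the function $\eta^n\beta_j\widehat P$ is a
polynomial in $(z,w)$ for large $n$. Put
\[
b_j=u(0,0)\,\eta^n\beta_j\widehat P/P .
\]
By Proposition \ref{cluster}(i), $b_j-\beta_j\to0$ at $\zeta$. At each of the
other points of $Z$, the corresponding ideal $\mathcal I$ contains a power of
the maximal ideal. By Proposition \ref{cluster}(ii), $b_j$ is bounded near
those points once $n$ is large. Thus $b_j\in\mcA$.

Let $\rho(\chi)=\zeta$. The polynomial $h=(2+z+w)/4$ peaks at $\zeta$, and
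$\chi(F)=\chi(Fh^n)$ for all $F\in\mcA$ and all $n$. Letting $n\to\infty$
gives
\begin{equation}\label{peak}
|\chi(F)|\le\limsup_{(z,w)\to\zeta}|F(z,w)| .
\end{equation}
Apply \eqref{peak} to polynomials in $b_1,\dots,b_M$. It shows that
$\lambda=(\chi(b_1),\dots,\chi(b_M))$ lies in the polynomial hull of
$\Lambda$, which is $\Lambda$ itself.

If $Q/P$ is bounded, then $Q\in\mathcal I$ by Theorem \ref{model}(b).
Proposition \ref{cluster}(ii) and \eqref{peak} then give
$\chi(Q/P)=\pi_Q(\lambda)$. So $\chi$ is the limit of evaluations along any
sequence tending to $\zeta$ on which $\beta\to\lambda$. Conversely, for each
$\lambda\in\Lambda$, the limit along such a sequence exists and defines a
character. Hence $\chi\mapsto\lambda$ is a homeomorphism of
$\rho^{-1}(\zeta)$ onto the contractible set $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ratthm}]
Necessity follows from the Cauchy--Schwarz inequality. Suppose that
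$|f|\ge\delta>0$, and form $\mcA$ from a common denominator of the $f_j$. By
Proposition \ref{spectrum}, no character vanishes on all of the $f_j$. Hence
\eqref{bezout} has a solution in $\mcA$. Approximate it by
$h_1,\dots,h_m\in\mcR$ so closely that $F=\sum f_jh_j$ satisfies
$|F-1|\le1/2$ on $\D^2$. Then the functions $g_j=h_j/F$ belong to $\mcR$ and
solve \eqref{bezout}.
\end{proof}

For the next proof we use the Novodvorskii--Taylor theorem
\cite{Novodvorskii,Taylor}. For a commutative unital complex Banach algebra,
it says that the Gelfand transform induces a bijection from isomorphism
classes of finitely generated projective modules to isomorphism classes of
complex vector bundles on the character space. This route to freeness is
known from \cite{BS}.

\begin{proof}[Proof of Theorem \ref{freethm}]
Form $\mcA$ from a common denominator of the entries of $E$. Collapsing a
closed contractible subset of a compact Hausdorff space does not change the
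set of isomorphism classes of vector bundles \cite[Section 1.4]{Atiyah}.
Collapsing each fiber over $Z$ turns $X$ into $\overline{\D}^2$. So every
vector bundle on $X$ is trivial, and the range of $E$ is a free
$\mcA$-module. Thus $E=U_0V_0$ and $V_0U_0=I$ for some matrices $U_0,V_0$
over $\mcA$.

Choose matrices $U_1,V_1$ over $\mcR$ close to $U_0,V_0$. Then $W=V_1EU_1$ is
uniformly close to $I$, so it is invertible over $\mcR$. Put $U=EU_1$ and
$V=W^{-1}V_1E$, so that $VU=I$. The matrix $E-UV$ is idempotent, and its norm
is less than $1$ if the approximation is close enough. It is therefore zero.
\end{proof}

\section{One variable estimates with real parameters}\label{sec:onevar}

We turn to Theorem \ref{mainthm}. Apply the Cayley transform in each variable
and clear denominators. We may then assume that $f=Q/P$ maps $\uhp^d$ into
the closed unit ball of $\C^m$, where $P$ has no zeros in $\uhp^d$ and has
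degree at most $N$ in each variable. For $w\in\uhp^d$ write
\[
\ap{w}=\prod_{j=1}^d\frac{|w_j|}{\Im w_j}.
\]
For $t\in(0,\infty)^d$ and $\epsilon\in\{\pm1\}^d$ write
$\epsilon t=(\epsilon_1t_1,\dots,\epsilon_dt_d)$. This section removes the
numerator from the problem.

\begin{prop}\label{reflect}
Let $w\in\uhp^d$ and $t_j=|w_j|$. For every $k$ and every
$\epsilon\in\{\pm1\}^d$ with $\epsilon_k=-1$,
\[
\Im w_k\,|\partial_kf(w)|\le 2^d\ap{w}\,
\min\left\{1,\ \log\left|\frac{P(it)}{P(i\epsilon t)}\right|\right\}.
\]
\end{prop}

We begin with a known Bernstein-type inequality (compare \cite{Dyakonov}).
Its right side is the normalized diagonal of the de Branges kernel used in
\cite[Section 4]{Knese24}.

\begin{lemma}\label{bernstein}
Let $p$ be a one-variable polynomial without zeros in $\uhp$, and put
$\theta=\bar p/p$. Let $q$ be a $\C^m$-valued polynomial such that $F=q/p$
satisfies $|F|\le1$ on $\uhp$. Then
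\[
2\Im w\,|F'(w)|\le 1-|\theta(w)|^2\qquad(w\in\uhp).
\]
\end{lemma}

\begin{proof}
The function $\theta$ is inner. On $\R$, the product $\theta\overline F$
equals $\bar q/p$, which is analytic and bounded on $\uhp$. Map $\uhp$ onto
$\D$ so that $w$ goes to $0$. In the new variable $\zeta$, both
$F\overline\theta$ and $F\overline\theta^2$ are conjugate analytic. Hence
\[
F'(0)=\int_\T F\,\bar\zeta\,\bigl(1-\theta(0)\overline{\theta}\bigr)^2\,
\frac{|d\zeta|}{2\pi}.
\]
The mean of $|1-\theta(0)\overline\theta|^2$ over $\T$ is $1-|\theta(0)|^2$,
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reflect}]
We may take $k=1$. We use Harnack's inequality in the form
\begin{equation}\label{harnack}
h(\xi)\le \frac{2|\xi|}{\Im \xi}\,h(i|\xi|)
\end{equation}
for nonnegative harmonic functions $h$ on $\uhp$.

For almost every $x\in\R^{d-1}$, the polynomial $p=P(\cdot,x)$ is not
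identically zero. By Hurwitz's theorem it then has no zeros in $\uhp$, and
$|f(\cdot,x)|\le1$ there by continuity. Let $\theta_x=\bar p/p$. Choose $c$
with $|c|=1$ and $c\,\theta_x(it_1)\ge0$, and put $h=1-\Re(c\,\theta_x)$.
Since $1-|\theta_x|^2\le 2h$, Lemma \ref{bernstein} and \eqref{harnack} give
\[
\Im w_1\,|\partial_1f(w_1,x)|\le\frac{2|w_1|}{\Im w_1}\,
\bigl(1-|\theta_x(it_1)|\bigr).
\]

The function $\partial_1f(w_1,\cdot)$ is bounded and analytic on
$\uhp^{d-1}$, so it is the Poisson integral of these boundary values. Let
$\nu$ be the product Poisson measure for the point $(it_2,\dots,it_d)$.
Applying \eqref{harnack} to each Poisson kernel, we obtain
\[
\Im w_1\,|\partial_1f(w)|\le2^d\ap w\int\bigl(1-|\theta_x(it_1)|\bigr)\,d\nu(x).
\]
The integral is at most $1$. Since $1-r\le-\log r$, it is also at most
\begin{equation}\label{twologs}
\int\log|P(it_1,x)|\,d\nu(x)-\int\log|P(-it_1,x)|\,d\nu(x).
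\end{equation}

In one variable, the Poisson average of $\log|x-\xi|$ at $i\tau$ is
$\log\max\{|i\tau-\xi|,|i\tau+\xi|\}$. So for any polynomial $p$, the average
of $\log|p|$ is at least $\log|p(\pm i\tau)|$, with either sign. It equals
$\log|p(i\tau)|$ when $p$ has no zeros in $\uhp$.

Apply this in one variable after another. The second integral in
\eqref{twologs} is at least $\log|P(i\epsilon t)|$. In the first integral,
Hurwitz's theorem shows that almost every slice that occurs has no zeros in
$\uhp$. So the first integral equals $\log|P(it)|$.
\end{proof}

\section{A monomial model in several variables}\label{sec:monomial}

Call a quantity \emph{polynomially bounded} if it is at most $CN^C$, where
$C$ depends only on $d$. This section proves the main estimate of the paper.

\begin{theorem}\label{scales}
There are a nonempty finite set $S\subset\R$ and a number $R_0>0$, with $\#S$
and $R_0$ polynomially bounded, such that the function
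\[
\omega(\tau)=\min\left\{1,\ \exp\Bigl(R_0-\frac{\dist(\log \tau,S)}{4d}\Bigr)\right\}
\]
satisfies
\[
\Im w_k\,|\partial_kf(w)|\le2^d\ap w\,\omega(|w_k|)
\qquad(w\in\uhp^d,\ 1\le k\le d).
\]
\end{theorem}

This can be read as a uniform, multi-scale relative of the existence of
non-tangential limits for bounded rational functions. That fact also rests on
a symmetry of the leading terms of $P$; see \cite{Knese15,BKPS}.

Write $P=\sum c_\alpha w^\alpha$, summing over the exponents with
$c_\alpha\ne0$. For $a\in\R^d$ put
\[
\ell_\alpha(a)=\log|c_\alpha|+\alpha\cdot a,\qquad
\mu(a)=\max_\alpha\ell_\alpha(a).
\]
We call $\mu(a)-\ell_\alpha(a)$ the \emph{defect} of $\alpha$ at $a$. The
first lemma says that stability limits cancellation among the monomials.

\begin{lemma}\label{nocancel}
Suppose that $\Im w_j\ge|w_j|/2>0$ and $a_j=\log|w_j|$ for all $j$. Then
$|P(w)|\ge5^{-dN}e^{\mu(a)}$.
\end{lemma}

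\begin{proof}
Let $|w_j'|=|w_j|$ for all $j$. The polynomial $\xi\mapsto P(w+\xi(w'-w))$
has degree at most $dN$ and no zeros in $|\xi|<1/4$. Factoring it gives
$|P(w')|\le5^{dN}|P(w)|$. Now apply Cauchy's estimates on the torus of all
such $w'$.
\end{proof}

Let $\mathcal U$ be the set of vectors $\pm e_j$ and $\pm e_j\pm e_l$ with
$j\ne l$, where $e_1,\dots,e_d$ is the standard basis. The edges of the
Newton polytope of a stable polynomial point in these directions; compare
Br\"and\'en \cite{Branden}. We need a version of this fact that tolerates
small extra terms. Put
\[
\Theta=1+\log\bigl((N+1)^d\,5^{dN}(4N)^{2N}\bigr).
\]

\begin{lemma}\label{edges}
Suppose that the exponents with defect less than $\Theta$ at $a$ lie on a
line, and that two distinct exponents $\alpha,\alpha'$ have defect $0$. Then
$\alpha-\alpha'=nu$ for some $u\in\mathcal U$ and some integer $1\le n\le N$.
\end{lemma}

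\begin{proof}
After rescaling we may assume that $a=0$ and $\mu(0)=0$. Write
$\alpha-\alpha'=nu$, where $u$ is a primitive integer vector and
$1\le n\le N$. The monomials with defect less than $\Theta$ add up to
$w^{\alpha_0}p(w^u)$ for some exponent $\alpha_0$ and some polynomial $p$ of
degree at most $N$. The largest modulus among the coefficients of $p$ is
attained at least twice.

We claim that $p$ has a root $\xi_0$ with $1/(4N)\le|\xi_0|\le4N$. Otherwise
$p(\xi)$ is a monomial $c\xi^r$ times at most $N$ factors of the form
$1-\gamma\xi^{\pm1}$ with $|\gamma|<1/(4N)$. The moduli of the coefficients
of $p(\xi)-c\xi^r$ then add up to at most $(e^{1/4}-1)|c|<|c|/3$. So $p$ has
a unique largest coefficient, a contradiction.

Suppose that $\sum|u_j|\ge3$. As the arguments of the $w_j$ range over
$[\pi/6,5\pi/6]$, the argument of $w^u$ sweeps an interval of length at least
$2\pi$. We can therefore solve $w^u=\xi_0$ with such arguments, with one
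modulus $|w_j|$ in $[1/(4N),4N]$ and all the others equal to $1$. At this
point the monomials with defect less than $\Theta$ cancel. By Lemma
\ref{nocancel},
\[
5^{-dN}(4N)^{-N}\le|P(w)|\le(N+1)^d(4N)^Ne^{-\Theta}.
\]
This contradicts the choice of $\Theta$. So $\sum|u_j|\le2$, which means that
$u\in\mathcal U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scales}]
Let $B$ be the set of numbers $\frac1n\log|c_{\alpha'}/c_\alpha|$, where
$\alpha,\alpha'$ are exponents and $n=1,\dots,N$. It is symmetric and
contains $0$. Let $S$ consist of all sums of $2d$ elements of $B$, together
with the halves of these sums. Its size is polynomially bounded.

Fix $k$ and $w$. Put $t_j=|w_j|$, $a_j=\log t_j$ and
$R=\dist(a_k,S)/(4d)$. If $R\le R_0$, where $R_0$ will be chosen below, then
$\omega(t_k)=1$ and Proposition \ref{reflect} already gives the result. So
assume that $R>R_0$. Let
\[
\mathcal V=\{v\in\{0,\pm1\}^d: v_k=1\}.
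\]

\emph{Step 1: a nearby point in general position.} We find a point $a^*$ with
$\|a^*-a\|_\infty\le R_1$, where $R_1$ is polynomially bounded, that has the
following property. At every point of every line $a^*+\R v$ with
$v\in\mathcal V$, the exponents with defect less than $\Theta$ are collinear.

Suppose that three non-collinear exponents $\alpha,\alpha',\alpha''$ have
defect less than $\Theta$ at some point of $a^*+\R v$. There are integers
$n_1,n_2$, not both zero and of modulus at most $dN$, for which
\[
n_1(\ell_\alpha-\ell_{\alpha'})+n_2(\ell_\alpha-\ell_{\alpha''})
\]
is constant in the direction $v$. They depend only on $v$ and the three
exponents. This affine function has a nonzero integer gradient, and its
modulus at $a^*$ is at most $2dN\Theta$. Thus $a^*$ lies in one of at most
$3^d(N+1)^{3d}$ fixed slabs. Each slab occupies a fraction at most
$2dN\Theta/R_1$ of the cube $\|a^*-a\|_\infty\le R_1$. A polynomially bounded
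choice of $R_1$ therefore leaves a point outside all of them. We require
$R_0\ge R_1$.

\emph{Step 2: a direction in which $\mu$ is affine.} Call $u\in\mathcal U$
\emph{tight} if $\dist(u\cdot a^*,B)\le2R$. Form a graph on $\{1,\dots,d\}$
by joining $j$ and $l$ when $e_j+e_l$ or $e_j-e_l$ is tight. Let $J$ be the
component containing $k$. Choose a spanning tree of $J$ and one tight vector
for each of its edges. There is a unique $v\in\mathcal V$ that has support
$J$ and is orthogonal to the chosen vectors. Following the tree from $k$ to
$j\in J$, we see that
\begin{equation}\label{tree}
a_j^*-v_ja_k^*\ \text{ is within }2(d-1)R\text{ of a sum of }d-1
\text{ elements of }B.
\end{equation}

We claim that $\mu$ is affine on the segment $a^*+[-R,R]v$. If it is not,
then at some point $a'$ of the segment two exponents $\alpha,\alpha'$ with
$v\cdot\alpha\ne v\cdot\alpha'$ have defect $0$. By Step 1 and Lemma
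\ref{edges}, $\alpha-\alpha'=nu$ with $u\in\mathcal U$. The equation
$\ell_\alpha(a')=\ell_{\alpha'}(a')$ shows that $u\cdot a'\in B$, so $u$ is
tight. Since $u\cdot v\ne0$, the support of $u$ meets $J$, and hence it is
contained in $J$. By \eqref{tree}, the number
\[
(u\cdot v)\,a_k^*=u\cdot a^*-\sum_ju_j(a_j^*-v_ja_k^*)
\]
is within $(4d-2)R$ of a sum of $2d-1$ elements of $B$. As $|u\cdot v|$ is
$1$ or $2$, we get
\[
4dR=\dist(a_k,S)\le(4d-2)R+R_1 .
\]
This is impossible because $R>R_1$, and the claim follows.

\emph{Step 3: the sign change.} Let $\kappa$ be the slope of
$r\mapsto\mu(a^*+rv)$ on $[-R,R]$. It is an integer. Suppose that
$v\cdot\alpha\ne\kappa$. Since $\ell_\alpha\le\mu$ at both ends of the
segment, the defect of $\alpha$ at $a^*$ is at least $R$. Its defect at $a$
is then at least $R-dNR_1$.

Put $\epsilon_j=(-1)^{v_j}$, so that $\epsilon_k=-1$. This sign change
multiplies every monomial with $v\cdot\alpha=\kappa$ by $(-1)^\kappa$. By
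Lemma \ref{nocancel},
\[
|P(i\epsilon t)-(-1)^\kappa P(it)|\le2(N+1)^d5^{dN}e^{dNR_1-R}\,|P(it)|.
\]
Now choose $R_0=dNR_1+\log(4(N+1)^d5^{dN})$. The right side becomes
$\frac12e^{R_0-R}|P(it)|$, and so
\[
\log|P(it)/P(i\epsilon t)|\le e^{R_0-R}=\omega(t_k).
\]
Proposition \ref{reflect} completes the proof.
\end{proof}

\section{Bounded solutions on the polydisk}\label{sec:polydisk}

We now prove Theorem \ref{mainthm}. The algebra is H\"ormander's Koszul
complex argument \cite{Hormander}, applied in one variable at a time. The
kernel is a weighted Cauchy kernel of the kind found in \cite{BA}.

Put $\Omega=\omega^{1/d}$. Then $0<\Omega\le1$, and the quantity
\[
K=1+\int_0^\infty\Omega(\tau)\,\frac{d\tau}{\tau}\le1+\#S\,(8dR_0+8d^2)
\]
is polynomially bounded. Fix $n_0=2^{d+1}$, and for a function $v$ on $\uhp$
define
\[
Tv(z)=\frac1\pi\int_\uhp\frac{v(\xi)}{z-\xi}
\left(\frac{\xi-\bar\xi}{z-\bar\xi}\right)^{n_0}dA(\xi).
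\]

\begin{lemma}\label{dbar}
Let $1\le p\le n_0-1$, and let $v$ be smooth on $\uhp$ with
\[
|v(\xi)|\le\left(\frac{|\xi|}{\Im\xi}\right)^p\frac{\Omega(|\xi|)}{\Im\xi}.
\]
Then $Tv$ is smooth, $\bar\partial Tv=v$, and
$|Tv(z)|\le CK(|z|/\Im z)^p$, where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Since $\Im\xi\le|z-\bar\xi|$, the modulus of the integrand is at most
\[
C\,\frac{|\xi|^p\,\Omega(|\xi|)}{|z-\xi|\,|z-\bar\xi|^{p+1}}.
\]
On $|\xi|\ge2|z|$ this is at most $C\Omega(|\xi|)/|\xi|^2$, whose integral is
at most $CK$. On $|\xi|\le2|z|$ we use
$|z-\bar\xi|\ge\max\{|z-\xi|,\Im z\}$. In polar coordinates about $z$, this
region contributes at most
\[
C|z|^p\int_0^\infty\frac{dr}{\max\{r,\Im z\}^{p+1}}\le C\,(|z|/\Im z)^p.
\]

For the remaining claims, split $v$ with a smooth compactly supported cutoff
that equals $1$ near a given point. The part of $v$ that vanishes near the
point contributes an analytic function there. The compactly supported part is
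handled by the Cauchy--Pompeiu formula, because the weight is analytic in $z$
and equals $1$ at $z=\xi$.
\end{proof}

We need notation for the estimates that survive each step. Let $D$ be a
product of the operators $\partial_j$ and $\bar\partial_j$, with total order
$n_j$ in the $j$-th variable. We say that a smooth function $F$ on $\uhp^d$
belongs to $\mcS_k^p$ if
\begin{equation}\label{symbol}
|DF(w)|\le C(N/\delta)^C\,\ap w^p
\prod_{j:\,n_j>0}\frac{\Omega(|w_j|)}{(\Im w_j)^{n_j}}
\end{equation}
for every $D$ that involves only the variables $w_{k+1},\dots,w_d$, including
the identity. Here $C$ may depend only on $d$ and $D$. We use Euclidean norms
for vectors and Hilbert--Schmidt norms for matrices, so that $m$ never enters
the constants. Since $\Omega\le1$, the Leibniz rule shows that a product of
elements of $\mcS_k^p$ and $\mcS_k^{p'}$ belongs to $\mcS_k^{p+p'}$.

\begin{lemma}\label{start}
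If $\delta\le|f|\le1$, then $f$ and $\sigma_0=\bar f/|f|^2$ belong to
$\mcS_0^1$.
\end{lemma}

\begin{proof}
Call $\prod_j(\Im w_j)^{n_j}DF(w)$ a normalized derivative of $F$. By
Cauchy's estimates, each normalized derivative of $f$ is bounded. One that
involves $\partial_j$ is also at most $C\ap w\omega(|w_j|)$. To see this,
apply Theorem \ref{scales} and Cauchy's estimates on the polydisk centered at
$w$ with radii $\frac12\Im w_l$. The weights change only by bounded factors
on that polydisk.

By the chain rule, each normalized derivative of $\sigma_0$ is bounded by
$C\delta^{-C}$ times a sum of products of norms of normalized derivatives of
$f$. If $n_j>0$, every product contains a factor that involves $\partial_j$.
So for both $f$ and $\sigma_0$, a normalized derivative of positive order is
at most
\[
C\delta^{-C}\ap w\min_{j:\,n_j>0}\omega(|w_j|)
\le C\delta^{-C}\ap w\prod_{j:\,n_j>0}\Omega(|w_j|).
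\]
The estimates of order zero are immediate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Regard $f$ as a column vector, and put $p_k=2^{k+1}-1$. For $k=0,\dots,d$ we
construct $\sigma_k\in\mcS_k^{p_k}$ that is analytic in $w_1,\dots,w_k$ and
satisfies $f^{\top}\sigma_k=1$. Lemma \ref{start} provides $\sigma_0$.

Given $\sigma=\sigma_{k-1}$, define
\[
v=(\bar\partial_k\sigma)\sigma^{\top}-\sigma(\bar\partial_k\sigma)^{\top},
\qquad \sigma_k=\sigma-(T_kv)f,
\]
where $T_k$ is the operator $T$ acting in the $k$-th variable. Let $D$
involve only $w_{k+1},\dots,w_d$. By the Leibniz rule, $Dv$ satisfies
\eqref{symbol} with exponent $p=2p_{k-1}\le n_0-1$ and with an additional
factor $\Omega(|w_k|)/\Im w_k$. So Lemma \ref{dbar} applies to $Dv$ in the
$k$-th variable.

These bounds are locally uniform in the other variables. We may therefore
differentiate under the integral, and $T_kv$ inherits from $v$ its
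analyticity in $w_1,\dots,w_{k-1}$. The cutoff argument in Lemma \ref{dbar}
shows that $T_kv$ is jointly smooth. Hence $T_kv\in\mcS_k^{2p_{k-1}}$, and
consequently $\sigma_k\in\mcS_k^{p_k}$.

Differentiating $f^{\top}\sigma=1$ gives $f^{\top}\bar\partial_k\sigma=0$.
Thus $vf=\bar\partial_k\sigma$, and so $\bar\partial_k\sigma_k=0$. Since
$T_kv$ is skew-symmetric, we also have $f^{\top}\sigma_k=1$. This completes
the induction.

The function $g=\sigma_d$ is analytic and solves \eqref{bezout}. As
$\ap{it}=1$, it satisfies
\[
|g(it)|\le C(N/\delta)^C\qquad(t\in(0,\infty)^d).
\]
Finally, observe that $\Omega$ entered only the estimates, and not the
formulas that define $g$. Those formulas commute with translation by any
$x\in\R^d$. The translate $f(x+\cdot)$ satisfies our hypotheses with the same
$N$ and $\delta$, so the same bound holds for $|g(x+it)|$. Every point of
$\uhp^d$ has this form. Undoing the Cayley transform proves the theorem.
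\end{proof}

\section{Appendix: Feedback stabilization in two variables}

The elements of $\mcR$ are the rational transfer functions of quarter-plane
filters that act boundedly on $\ell^2$. Let $G$ be a $q\times r$ matrix of
rational functions of two variables. An $r\times q$ rational matrix $H$
\emph{stabilizes} $G$ if $\det(I-HG)\not\equiv0$ and the closed-loop matrix
\[
E=\begin{pmatrix}I\\ G\end{pmatrix}(I-HG)^{-1}
\begin{pmatrix}I&-H\end{pmatrix}
\]
has entries in $\mcR$.

The question of whether stabilizability over a given ring forces a coprime
factorization goes back to Vidyasagar, Schneider and Francis \cite{VSF}. The
usual multidimensional theory \cite{GB,Quadrat} answers it for the smaller
ring of rational functions without poles on the closed polydisk. That theory
excludes scalar systems that have a point of indeterminacy on the torus, such
as $f_1/f_2$ from Example \ref{first}. The next result includes them.

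\begin{corollary}\label{feedback}
A rational matrix $G$ has a rational stabilizer if and only if
$G=F_1F_2^{-1}$, where $F_1,F_2$ are matrices over $\mcR$ with
$\det F_2\not\equiv0$ and
\[
F_1^*F_1+F_2^*F_2\ge\delta^2I\quad\text{on }\D^2
\]
for some $\delta>0$. In that case $X_1F_1+X_2F_2=I$ for some matrices
$X_1,X_2$ over $\mcR$.
\end{corollary}

\begin{proof}
Suppose that $H$ stabilizes $G$. Then $E$ is an idempotent of rank $r$. By
Theorem \ref{freethm}, $E=UV$ with $VU=I_r$. Since $U=EU$, we have
$U=\binom{F_2}{F_1}$ with $F_1=GF_2$. The bounded left inverse $V$ gives the
required lower bound, and it also shows that $\det F_2\not\equiv0$.

Conversely, suppose that $U=\binom{F_2}{F_1}$ is bounded below. We use
Fuhrmann's reduction to the scalar case \cite{Fuhrmann}. For each set $J$ of
$r$ rows, let $\Pi_J$ be the matrix that selects those rows. The
Cauchy--Binet formula gives $\sum_J|\det\Pi_JU|^2\ge\delta^{2r}$. By Theorem
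\ref{ratthm}, there are $g_J\in\mcR$ with $\sum_Jg_J\det\Pi_JU=1$. Then
\[
V=\sum_Jg_J\operatorname{adj}(\Pi_JU)\,\Pi_J
\]
is a left inverse of $U$ over $\mcR$.

Choose $\zeta\in\D^2$ with $F_2(\zeta)$ invertible, and let $Y$ be the
constant matrix $(F_2(\zeta)^{-1}\ \ 0)$. The matrix
$(X_2\ \ X_1)=V+Y(I-UV)$ is another left inverse of $U$, and it equals $Y$ at
$\zeta$. Hence $\det X_2\not\equiv0$. For $H=-X_2^{-1}X_1$ we get
$(I-HG)^{-1}=F_2X_2$. So $E=U\,(X_2\ \ X_1)$, which has entries in $\mcR$.
\end{proof}

\end{document}
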